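\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Proj}{Proj}

\title[Super-rigidity of affine Fano varieties]{A criterion for the super-rigidity of affine Fano varieties, and complements of del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

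\begin{document}
\begin{abstract}
We prove that an affine Fano variety is super-rigid if and only if the $\alpha$-invariant of its boundary is at least $1$. Cheltsov, Dubouloz and Park showed that this condition is sufficient, and did not expect it to be necessary. When it fails, the variety has infinitely many Fano completions, but its automorphisms may still all extend to the given one. For the complement of a Du Val del Pezzo surface of degree at most $3$, we show that they all extend exactly when the surface has no anticanonical polar cylinder, as the same authors conjectured.
\end{abstract}
\maketitle

\section{Introduction}
We work over an algebraically closed field $\k$ of characteristic zero. Let $V$ be an affine variety of dimension at least $2$. A \emph{Fano completion} of $V$ is a pair $(X,S)$ with an identification $V=X\setminus S$, where $X$ is a normal $\Q$-factorial projective variety of Picard rank $1$, the divisor $S$ is prime, $(X,S)$ is purely log terminal (plt), and $-(K_X+S)$ is ample. We call the number $r>0$ with $-(K_X+S)\sim_\Q rS$ its \emph{index}. Following I.~Cheltsov, A.~Dubouloz and J.~Park \cite{CDP}, a variety with such a completion is an \emph{affine Fano variety}. Examples are the quotients of $\A^n$ by finite linear groups and the complements of smooth hypersurfaces of degree at most $n$ in $\p^n$.

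The affine counterpart of birational super-rigidity is the following notion.

\begin{definition}[\cite{CDP}]
The affine Fano variety $V=X\setminus S$ is \emph{super-rigid} if
\begin{enumerate}[$(a)$]
\item every isomorphism from $V$ to an affine Fano variety $X'\setminus S'$ extends to an isomorphism $X\to X'$, and
\item no open subset of $V$ is a relative affine Fano variety over a base of positive dimension (for instance a cylinder $Z\times\A^1$).
\end{enumerate}
\end{definition}

Write $(K_X+S)|_S=K_S+\Delta_S$, where $\Delta_S$ is the different. Then $(S,\Delta_S)$ is a klt log Fano pair. Its invariant $\alpha(S,\Delta_S)$ is the supremum of the $\lambda$ such that $(S,\Delta_S+\lambda D)$ is log canonical (lc) for all effective $D\sim_\Q-(K_S+\Delta_S)$. By \cite[Theorem~B]{CDP}, if $\alpha(S,\Delta_S)\ge1$ then $V$ is super-rigid.

Which affine Fano varieties are super-rigid? In \cite{CDP} the inequality is shown to be necessary for quotients of $\A^n$ with $n\le4$. The authors consider its necessity in general very unlikely. They expect smooth affine cubic threefolds, where $\alpha<1$, to be super-rigid, and they leave open the case of the complement of a smooth hypersurface of degree $n$ in $\p^n$. Our main result answers the question in every dimension.

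\begin{theorem}\label{Thm:Criterion}
Let $V$ be an affine Fano variety with Fano completion $(X,S)$. The following are equivalent.
\begin{enumerate}[$(1)$]
\item The variety $V$ is super-rigid.
\item The identity of $V$ extends to an isomorphism between any two Fano completions.
\item The indices of the Fano completions of $V$ are bounded.
\item $\alpha(S,\Delta_S)\ge1$.
\end{enumerate}
\end{theorem}

\begin{remark}
In particular $(a)$ implies $(b)$, and $V$ has either a single Fano completion or infinitely many that are pairwise non-isomorphic as pairs.
\end{remark}

The idea is to find divisors $E$ over $X$ whose log discrepancy for $(X,S)$ is very small compared with $\ord_E(S)$, and to exchange $S$ for one of them. The closest earlier result is local: Yu.~Prokhorov and S.~Kudryavtsev showed that the same inequality characterises the singularities with a unique plt blow-up \cite{Pro}, \cite{Kud}. We use the tie-breaking method behind the construction of such blow-ups (see also \cite[Lemma~1]{Xu}). A similar perturbation of the canonical valuation of a cone is used by C.~Li \cite{Li}.

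\bigskip

One motivation for super-rigidity is that it implies $\Aut(V)=\Aut(X,S)$. Let $S$ be a del Pezzo surface of degree $3$, $2$ or $1$ with at most Du Val singularities, anticanonically embedded in
$$\p=\p^3,\qquad \p(1,1,1,2)\qquad\text{or}\qquad\p(1,1,2,3).$$
Then $\p\setminus S$ is an affine Fano variety. A \emph{$(-K_S)$-polar cylinder} is an open subset $Z\times\A^1$ of $S$ whose complement is the support of an effective divisor $\Q$-linearly equivalent to $-K_S$. Theorem~\ref{Thm:Criterion} shows that $\p\setminus S$ can fail to be super-rigid even when there is no such cylinder. By a different method we nevertheless obtain the following statement, conjectured by Cheltsov, Dubouloz and Park (see \cite[\S4]{CDP} and \cite{Park}).

\begin{theorem}\label{Thm:Aut}
With $S\subset\p$ as above, $\Aut(\p\setminus S)=\Aut(\p,S)$ if and only if $S$ contains no $(-K_S)$-polar cylinder.
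\end{theorem}

The ``only if'' part follows from \cite[Theorem~C]{CDP}, and smooth surfaces of degree $1$ are treated in the same article. In the absence of a cylinder, Park proved that $\p\setminus S$ has no action of the additive group \cite{Park}. This does not exclude other automorphisms, for instance an infinite discrete group. The case of smooth cubics goes back to a question of M.~Gizatullin.

\bigskip

Section~\ref{Sec:Discr} says when a divisor over $X$ is the boundary of a Fano completion. We produce such divisors in Section~\ref{Sec:Changing} and prove Theorem~\ref{Thm:Criterion}. Section~\ref{Sec:Jac} compares degree functions by means of Jacobian derivations, and Theorem~\ref{Thm:Aut} is deduced in Section~\ref{Sec:Aut}. Section~\ref{Sec:Examples} applies Theorem~\ref{Thm:Criterion} to hypersurfaces and quotients.

\section{Discrepancies and completions}\label{Sec:Discr}
In this section and the next, $(X,S)$ is a Fano completion of $V$ of index $r$, and $\deg g=-\ord_S(g)$ for non-zero $g\in\k[V]$. The variety $X$ is klt. We write $A_{X,\Theta}(E)$ for the log discrepancy of a prime divisor $E$ over $X$ with respect to a $\Q$-divisor $\Theta$. Thus
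$$A_{X,\Theta}(E)=A_X(E)-\ord_E(\Theta),\qquad A_{X,S}(E)>0\ \text{ for }E\ne S.$$

We use three standard facts.
\begin{enumerate}[$(i)$]
\item If $B$ is effective and does not contain $S$, then $(X,S+B)$ is lc near $S$ if and only if $(S,\Delta_S+B|_S)$ is lc \cite[Theorem~4.9]{Kol}.
\item We have $\alpha(S,\Delta_S)>0$ \cite[\S9]{BHJ}.
\item An exceptional divisor of log discrepancy at most $1$ over a klt pair is the only exceptional divisor of some projective birational morphism with $\Q$-factorial source. A $\Q$-factorial variety of Fano type is a Mori dream space, so all its section rings are finitely generated \cite[Corollaries~1.4.3 and~1.3.2]{BCHM}.
\end{enumerate}

\begin{remark}\label{Rem:Form}
If $K_X+\Theta\sim_\Q0$, there is a rational $m$-canonical form $\omega$ with divisor $-m\Theta$, and $A_{X,\Theta}(E)=1+\frac1m\ord_E(\omega)$ for all $E$. On any other normal model $X'$, the form $\omega$ defines a divisor $\Theta'$ with $K_{X'}+\Theta'\sim_\Q0$ and with the same log discrepancies.
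\end{remark}

\begin{proposition}\label{Prop:Completion}
Let $E$ be an exceptional prime divisor over $X$ with the following properties.
\begin{enumerate}[$(1)$]
\item There is an effective $\Theta$ such that $-(K_X+\Theta)$ is ample, $A_{X,\Theta}(E)=0$, and $A_{X,\Theta}$ is positive on all other prime divisors over $X$.
\item There is $\varepsilon>0$ such that $-\ord_E(g)\ge\varepsilon\deg g$ for all non-zero $g\in\k[V]$.
\end{enumerate}
Then $V$ has a Fano completion $(X',S')$ with $\ord_{S'}=\ord_E$. Its index is
$$r'=r\ord_E(S)-A_{X,S}(E).$$
\end{proposition}
\begin{proof}
For small $\eta>0$ the pair $(X,(1-\eta)\Theta)$ is klt and log Fano, and $E$ has log discrepancy less than $1$. Let $Y\to X$ be the extraction of $E$ given by $(iii)$. The crepant pull-back of the pair is klt, with effective boundary and with nef and big anti-log-canonical divisor. So $Y$ is of Fano type.

The prime divisors of $Y$ are those of $V$, the strict transform $S_Y$ of $S$, and $E$. Fix an integer $C\ge1/\varepsilon$. By $(2)$, for $m\ge0$ we have
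$$F_m:=\{g\in\k[V]\mid\ord_E(g)\ge-m\}=H^0(Y,m(E+CS_Y)).$$
Hence $\mathcal R=\bigoplus_{m\ge0}F_mz^m$ is a finitely generated normal domain with $F_0=\k$. Put $X'=\Proj\mathcal R$. The open set $z\ne0$ is $V$, and its complement $S'$ supports an ample Cartier divisor. As $\ord_E$ is a valuation, $\mathcal R/z\mathcal R$ is a domain, so $S'$ is prime. The local ring at the generic point of $S'$ consists of the fractions $g/h$ with $g,h\in\k[V]$ and $\ord_E(g)\ge\ord_E(h)$. Thus $\ord_{S'}=\ord_E$.

The class group of $V$ is torsion, because $X$ is $\Q$-factorial of Picard rank $1$. Every Weil divisor on $X'$ is therefore $\Q$-linearly equivalent to a multiple of $S'$, and $X'$ is also $\Q$-factorial of Picard rank $1$.

Let $G$ be $\frac1m$ times a general member of $|-m(K_X+\Theta)|$, with $m$ large and divisible. By Bertini's theorem, $A_{X,\Theta+G}$ still vanishes on $E$ and is positive on all other divisors. Remark~\ref{Rem:Form}, applied to $\Theta+G$, gives $K_{X'}+S'+\Gamma\sim_\Q0$, where $\Gamma$ is the closure of $(\Theta+G)|_V$. It also shows that $(X',S'+\Gamma)$ is plt. Since $\Gamma$ is effective and non-zero, $(X',S')$ is plt and $-(K_{X'}+S')$ is ample.

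Finally, Remark~\ref{Rem:Form} applied to $(1+r)S$ gives $-r'=A_{X,(1+r)S}(E)$, which is the stated formula.
\end{proof}

The second hypothesis can be read off from the discrepancy. By $(ii)$ we may fix a rational number $\lambda$ with $0<\lambda<\alpha(S,\Delta_S)$.

\begin{lemma}\label{Lem:Negative}
Let $E\ne S$ be a prime divisor over $X$ with $\ord_E(S)=N\cdot A_{X,S}(E)$, where $N>\frac1{r\lambda}$. Then $E$ is exceptional and has property $(2)$ of Proposition~$\ref{Prop:Completion}$.
\end{lemma}
\begin{proof}
As $\ord_E(S)>0$, the centre of $E$ lies in $S$, and $E$ is exceptional. Let $g\in\k[V]$ have degree $m>0$, and write $\operatorname{div}(g)=G-mS$. Then $G$ is effective, does not contain $S$, and $\frac rmG|_S\sim_\Q-(K_S+\Delta_S)$. By $(i)$ and the choice of $\lambda$, the pair $(X,S+\frac{\lambda r}mG)$ is lc near $S$. Hence $\ord_E(G)\le\frac m{r\lambda}A_{X,S}(E)$, and
$$-\ord_E(g)=m\ord_E(S)-\ord_E(G)\ge m\Big(N-\frac1{r\lambda}\Big)A_{X,S}(E).$$
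Functions of degree $0$ are constant, so this proves the claim.
\end{proof}

\section{Changing the boundary}\label{Sec:Changing}
\begin{lemma}\label{Lem:B}
Assume $\alpha(S,\Delta_S)<1$. There is an effective $\Q$-divisor $B$ on $X$, not containing $S$, such that:
\begin{enumerate}[$(1)$]
\item $(X,S+B)$ is lc and $-(K_X+S+B)$ is ample;
\item for every large integer $N$, some prime divisor $T$ over $X$ satisfies $A_{X,S+B}(T)=0$ and $\ord_T(S)=N\ord_T(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(1)$ Choose an effective $D\sim_\Q rS|_S$ whose log canonical threshold $c$ with respect to $(S,\Delta_S)$ is less than $1$. For $m\ge2$ large and divisible, $mrS$ is Cartier and $mD$ is the divisor of a section of $\OO_X(mrS)|_S$. By Serre vanishing we may assume that this section extends to a section $\sigma$ on $X$. Let $\tau$ be a section with divisor $mrS$. Let $M$ be the divisor of $\sigma+\mu\tau$ for general $\mu\in\k$, and put $B=\frac cmM$.

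Then $B|_S=cD$, so $(X,S+B)$ is lc near $S$ by $(i)$. The pencil spanned by $\sigma$ and $\tau$ has no base point on $V$, so the pair is klt on $V$. Moreover $-(K_X+S+B)\sim_\Q(1-c)rS$ is ample.

$(2)$ Take a log resolution $W\to X$, and write the pull-back of $K_X+S+B$ as $K_W+S_W+\Gamma$. Then $(S_W,\Gamma|_{S_W})$ is the crepant pull-back of $(S,\Delta_S+cD)$, which is not klt. Hence some component $F$ of $\Gamma$ of coefficient $1$ meets $S_W$. We have $\ord_F(B)=A_{X,S}(F)>0$.

For coprime positive integers $a,b$, let $T$ be the divisor given by the weighted blow-up of a component of $S_W\cap F$, with weight $a$ on the equation of $S_W$ and weight $b$ on that of $F$. Then $A_{X,S+B}(T)=0$ and
$$\ord_T(S)=a+b\ord_F(S),\qquad\ord_T(B)=b\ord_F(B).$$
It suffices to take $a/b=N\ord_F(B)-\ord_F(S)$, which is positive for large $N$.
\end{proof}

The pair $(X,S+B)$ has many divisors of log discrepancy zero. We perturb it twice: first to keep only those with the prescribed ratio $N$, and then to keep only one.

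\begin{proposition}\label{Prop:Tie}
Assume $\alpha(S,\Delta_S)<1$. For every large integer $N$ there is a prime divisor $E\ne S$ over $X$ which has property $(1)$ of Proposition~$\ref{Prop:Completion}$ and satisfies $\ord_E(S)=N\cdot A_{X,S}(E)$.
\end{proposition}
\begin{proof}
Let $B$ and $T$ be given by Lemma~\ref{Lem:B}. Choose $\ell>0$ such that $\ell S$ and $\ell B$ are Cartier, and consider the ideal
$$\mathfrak a=\OO_X(-\ell S)+\OO_X(-\ell NB).$$
Let $\pi\colon W\to X$ be a projective log resolution of $(X,S+B)$ and of $\mathfrak a$ on which $T$ appears. Let $E_1,\dots,E_n$ be the exceptional divisors together with the strict transforms of the components of $S+B$. Put $s_i=\ord_{E_i}(S)$ and $b_i=\ord_{E_i}(B)$.

$a)$ Twist $\mathfrak a$ by an ample line bundle so that it becomes globally generated, and let $M$ be the divisor of a general section. Then
$$\pi^*M=M_W+\sum_i\ell\min(s_i,Nb_i)E_i,$$
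where $M_W$ is a general member of a linear system without base points. For a small rational $\eta>0$, the divisor
$$\Theta_0=(1-\eta)S+(1-N\eta)B+\frac{2\eta}\ell M$$
is effective and $-(K_X+\Theta_0)$ is ample. Its log discrepancies are
$$a_i:=A_{X,\Theta_0}(E_i)=A_{X,S+B}(E_i)+\eta\,|s_i-Nb_i|\ge0.$$
The set $I=\{i\mid a_i=0\}$ contains the index of $T$. It does not contain that of $S$, for which $s_i=1$ and $b_i=0$. For $i\in I$ we have $s_i=Nb_i=N\cdot A_{X,S}(E_i)$.

$b)$ As $X$ is $\Q$-factorial, some effective exceptional divisor is $\pi$-anti-ample. Ampleness being an open condition, we can choose positive rational numbers $e_i$ such that $\pi^*S-\sum e_iE_i$ is ample and the numbers $A_X(E_i)/e_i$, $i\in I$, are distinct. Let $\kappa>0$ be the smallest of these numbers, attained at $i_0$.

Let $H\sim_\Q\pi^*S-\sum e_iE_i$ be a small multiple of a general very ample divisor, and put $G=\pi_*(H+\sum e_iE_i)$. Then $G$ is effective and $\pi^*G=H+\sum e_iE_i$. For a small rational $\theta>0$ put
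$$\Theta=(1-\theta)\Theta_0+\theta\kappa G.$$
This divisor is effective, $-(K_X+\Theta)$ is ample, and
$$A_{X,\Theta}(E_i)=(1-\theta)a_i+\theta\big(A_X(E_i)-\kappa e_i\big)$$
is zero for $i=i_0$ and positive for all other $i$.

The crepant pull-back of $\Theta$ is supported on $\bigcup E_i\cup M_W\cup H$, which has simple normal crossings. The coefficient of $E_{i_0}$ is $1$ and all other coefficients are less than $1$. So every prime divisor over $X$ other than $E=E_{i_0}$ has positive log discrepancy.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Criterion}$]
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear, and $(4)\Rightarrow(1)$ is \cite[Theorem~B]{CDP}.

Suppose that $(4)$ fails. For large $N$, take $E$ as in Proposition~\ref{Prop:Tie}. By Lemma~\ref{Lem:Negative} and Proposition~\ref{Prop:Completion}, it is the boundary of a Fano completion of $V$ of index $(rN-1)A_{X,S}(E)$. If $j(K_X+S)$ is Cartier, then $jA_{X,S}(E)$ is a positive integer. So the index is at least $(rN-1)/j$, and $(3)$ fails.
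\end{proof}

\section{Degree functions and Jacobian derivations}\label{Sec:Jac}
\begin{definition}
A \emph{degree function} on a $\k$-domain $\Lambda$ is a map $\delta\colon\Lambda\setminus\{0\}\to\Z_{\ge0}$ such that $-\delta$ is a valuation trivial on $\k$; we set $\delta(0)=-\infty$. Its graded ring is the domain $\gr_\delta\Lambda=\bigoplus_{c\in\Q}\{\delta\le c\}/\{\delta<c\}$. We write $\bar g$ for the class of $g\ne0$ in degree $\delta(g)$. An algebra is \emph{rigid} if it has no non-zero locally nilpotent derivation.
\end{definition}

Given positive rational weights $w=(w_i)$ on the variables of a polynomial ring, we denote by $\deg_wh$ and $h_w$ the weighted degree and the leading form of a polynomial $h$.

Passing from a derivation to its leading part is the method of L.~Makar-Limanov \cite{ML}, and Jacobians are used to estimate degrees by I.~Shestakov and U.~Umirbaev \cite{SU}. In the next lemma, the derivation we start from need not be locally nilpotent.

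\begin{lemma}\label{Lem:Growth}
Let $\Lambda=\k[x_0,\dots,x_n]/I$ have a degree function $\delta$ such that $\gr_\delta\Lambda$ is finitely generated and rigid. Let $w$ be weights with $w_i\ge\delta(x_i)$. Let $\xi$ be a derivation of the polynomial ring which preserves $I$ and satisfies $\deg_w\xi(x_i)\le w_i+b$ for all $i$. Then $\delta(\xi g)\le\delta(g)+b$ for all $g\in\Lambda$.
\end{lemma}
\begin{proof}
We may assume that $\xi$ is non-zero on $\Lambda$. Choose $g_1,\dots,g_m$ such that the $\bar g_j$ generate $\gr_\delta\Lambda$. By induction on the degree, each $g\in\Lambda$ is a linear combination of monomials in the $g_j$ of degree at most $\delta(g)$. So $\xi$ raises degrees by at most $b'=\max_j(\delta(\xi g_j)-\delta(g_j))$, and it induces a non-zero homogeneous derivation $\bar\xi$ of $\gr_\delta\Lambda$ of degree $b'$.

Suppose $b'>b$. If $g\ne0$ is represented by a polynomial $h$, then for large $N$
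$$\delta(\xi^Ng)\le\deg_w(\xi^Nh)\le\deg_wh+Nb<\delta(g)+Nb'.$$
Thus $\bar\xi^N(\bar g)=0$. So $\bar\xi$ is locally nilpotent, a contradiction.
\end{proof}

Now let $S\subset\p$ be as in Theorem~\ref{Thm:Aut}. Let $P$ be the homogeneous coordinate ring of $\p$, with weights $a=(a_0,\dots,a_3)$. The anticanonical ring of $S$ is $R=P/(f)$, where $f$ has degree $e=\sum a_i-1\in\{3,4,6\}$. The equation $f$ is respectively a cubic form,
$$t^2+g(x_0,x_1,x_2),\qquad\text{or}\qquad t^2+s^3+g_4(x,y)s+g_6(x,y).$$
Put $\Lambda=P/(f-1)$. The least $a$-degree of a representative defines a degree function $\delta_0$ on $\Lambda$, with graded ring $R$.

\begin{lemma}\label{Lem:Reducible}
Let $p,q\in P$ be non-constant and $a$-homogeneous, with degrees adding up to $e$. Then some non-zero locally nilpotent derivation of $P$ kills both $p$ and $q$.
\end{lemma}
\begin{proof}
It suffices to find coordinates $y_0,\dots,y_3$ of $P$ with
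$$q\in\k[y_0,y_1],\qquad p=u(y_0,y_1)y_2+v(y_0,y_1,y_3).$$
Indeed, we then take $u\,\partial_{y_3}-(\partial_{y_3}v)\,\partial_{y_2}$ if $u\ne0$, and $\partial_{y_2}$ if $u=0$. By symmetry we may assume $\deg q\le\deg p$.

$a)$ If $e=3$, put $y_0=q$ and choose coordinates in which $[0:0:1:0]$ lies on the quadric $p=0$. The coefficient $u$ of $y_2$ in $p$ is a linear form in the other variables, and we choose $y_1$ so that $u\in\k[y_0,y_1]$.

$b)$ If $e\in\{4,6\}$ and $\deg q<e/2$, then $p=ut+v$, where $q,u,v$ do not involve $t$. Put $y_2=t$. For $e=4$, both $q$ and $u$ are linear. For $e=6$, one is linear and the other has degree $2$, so the latter lies in $\k[x,y]$ or can replace $s$ as a coordinate. In each case $q$ and $u$ depend on two coordinates only.

$c)$ Suppose $\deg p=\deg q=e/2$. If neither involves $t$, take $\partial_t$. Otherwise we may assume $q=t$ and $p=ct+p'$, where $p'$ is a ternary quadratic form if $e=4$, and $p'=u(x,y)s+v(x,y)$ if $e=6$. In suitable coordinates $p'$ is linear in a variable $y_2$, and its coefficient is a scalar multiple of another variable $y_1$. Put $y_0=t$.
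\end{proof}

\begin{proposition}\label{Prop:Weights}
Assume that $R$ is rigid, and let $\delta$ be a degree function on $\Lambda$ with $\gr_\delta\Lambda\cong R$ as graded algebras. Let $x_0,\dots,x_3$ be $a$-homogeneous coordinates of $P$, and let $w_i\ge\delta(x_i)$ be weights. Put $F=f_w$ and $d=\deg_wf$. Let
$$\rho\colon P\to\gr_\delta\Lambda$$
be the homomorphism sending $x_i$ to its class in degree $w_i$, which is zero if $w_i>\delta(x_i)$. Then $\rho(F)=0$.

If $\rho(\partial_jF)\ne0$ for some $j$, then $w$ is a permutation of $a$ and $d=e$. If in addition $w=a$, then $\delta=\delta_0$.
\end{proposition}
\begin{proof}
For $h\in P$, the class of $h$ in degree $\deg_wh$ is $\rho(h_w)$. So $\delta(h)=\deg_wh$ if and only if $\rho(h_w)\ne0$. As $f=1$ in $\Lambda$, we get $\rho(F)=0$.

$a)$ Say $\rho(\partial_0F)\ne0$. For $i=1,2,3$, the Jacobian derivation
$$\xi_i=(\partial_0f)\,\partial_i-(\partial_if)\,\partial_0$$
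kills $f$. By Lemma~\ref{Lem:Growth}, it induces a homogeneous derivation $\bar\xi_i$ of $\gr_\delta\Lambda$ of degree $d-w_0-w_i$. The matrix $(\bar\xi_i(\rho(x_j)))_{1\le i,j\le3}$ is $\rho(\partial_0F)$ times the identity. Hence $\rho(x_1),\rho(x_2),\rho(x_3)$ are algebraically independent.

The prime ideal $\ker\rho$ therefore has height $1$. So $\ker\rho=(p)$ and $F=pq$, where $p$ and $q$ are homogeneous for both $a$ and $w$. Since $\rho(\partial_0F)=\rho(\partial_0p)\rho(q)$, we have $\rho(q)\ne0$.

$b)$ For $h\in P$ non-zero in $\Lambda$, call $\deg_wh-\delta(h)\ge0$ the excess of $h$; it is a rational number with bounded denominator. If the excess is positive, then $h_w=pu$ for some $u$. The polynomial $qh-u(f-1)$ equals $qh$ in $\Lambda$ and has smaller excess than $h$. Repeating this, we find $N$ such that $q^Nh$ has a representative of excess zero. Thus $\rho(q)^N\bar h$ lies in the image of $\rho$, and
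$$(\gr_\delta\Lambda)[1/\rho(q)]=(P/(p))[1/q].$$

$c)$ Suppose that $q$ is not constant, and take the derivation of Lemma~\ref{Lem:Reducible}. After division by a power of $p$, it induces a non-zero locally nilpotent derivation of $(P/(p))[1/q]$ which kills $q$. Its product with a large power of $\rho(q)$ preserves the finitely generated subalgebra $\gr_\delta\Lambda\cong R$. This contradicts rigidity.

Hence $q$ is constant, and $P/(F)$, graded by $w$, is isomorphic to $R$. Neither $F$ nor $f$ has a linear term. Comparing the degrees of minimal generators, and then the Hilbert series, shows that $w$ is a permutation of $a$ and that $d=e$. If $w=a$, then $F=f$. By $b)$, each non-zero element of $\Lambda$ has a representative whose leading form is not divisible by $f$, and both $\delta$ and $\delta_0$ equal the degree of that representative.
\end{proof}

\section{Automorphisms of complements of del Pezzo surfaces}\label{Sec:Aut}
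We keep the notation of Section~\ref{Sec:Jac}, and use two known results.
\begin{enumerate}[$(A)$]
\item The ring $R$ is rigid if and only if $S$ has no $(-K_S)$-polar cylinder \cite{KPZ}.
\item The surface $S$ has no such cylinder exactly in the following cases \cite{CPW1}, \cite{CPW2}: it has degree $3$ and is smooth; it has degree $2$ and only singular points of type $\mathrm A_1$; it has degree $1$ and only singular points of types $\mathrm A_1,\mathrm A_2,\mathrm A_3,\mathrm D_4$.
\end{enumerate}

\begin{proposition}\label{Prop:Unique}
Assume that $S$ has no $(-K_S)$-polar cylinder. Then $\delta_0$ is the only degree function on $\Lambda$ whose graded ring is isomorphic to $R$ as a graded algebra.
\end{proposition}
\begin{proof}
Let $\delta$ be such a function. Choose the coordinates $x_i$ of weight $a_i=1$ adapted to the filtration by $\delta$, so that the $\bar x_i$ are linearly independent. Give them the weights $w_i=\delta(x_i)\ge1$. Then $\ker\rho$ contains no non-zero linear form in these coordinates. By $(A)$, Proposition~\ref{Prop:Weights} is available.

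\smallskip
\emph{Degree $3$.} Suppose that $\rho$ kills all partial derivatives of $F$. Then the cubic $F=0$ is singular along an irreducible subvariety of $\p^3$ which lies in no plane. The secant lines of this subvariety sweep out a dense subset of $\p^3$, and they lie in the cubic. This is absurd. So $w=(1,1,1,1)$ and $\delta=\delta_0$.

\smallskip
\emph{Degree $2$.} Put $w_t=\frac12\deg_wg$. Since $t^2=1-g$ in $\Lambda$, we have $w_t\ge\delta(t)$, and $F=t^2+g_w$. If some partial derivative of $F$ is not killed by $\rho$, then $d=4$, so $w_t=2$, $w=a$ and $\delta=\delta_0$.

Otherwise the quartic $g_w=0$ is singular along an irreducible subvariety of $\p^2$ which lies in no line. So $g_w=C^2$ for a non-degenerate quadratic form $C$. The weights $w_0\ge w_1\ge w_2$ are not all equal, because $S$ is irreducible. As $C$ is $w$-homogeneous and non-degenerate, its degree is $w_0+w_2=2w_1$, and $w_0>w_1$. Every monomial $x_0^ix_1^jx_2^l$ of $g$ has $w$-degree at most $4w_1$, which means $i\le l$. The only possible monomial with $i\ge2$ is then $x_0^2x_2^2$. Thus $[1:0:0]$ is a singular point of $g=0$ which is not a node, contradicting $(B)$.

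\smallskip
\emph{Degree $1$.} Assume $w_x\ge w_y$, write $f=t^2+g$, and put
$$w_s=\max\big(\delta(s),\tfrac12\deg_wg_4,\tfrac13\deg_wg_6\big),\qquad w_t=\tfrac32w_s\ge\delta(t).$$
Then $F=t^2+s^3+G_4s+G_6$, where $G_i$ is zero or the leading form of $g_i$. If some partial derivative of $F$ is not killed by $\rho$, then $d=6$, so $w_s=2$, $w_t=3$, $w=a$ and $\delta=\delta_0$. We assume that all are killed, and derive a contradiction.

$a)$ Now $\rho(t)=0$, and $\rho(s)$ is a multiple root of $Z^3+\rho(G_4)Z+\rho(G_6)$. The forms $G_4,G_6$ are not both zero, since otherwise $w_s=\delta(s)$ and $\rho(s)\ne0$. The binary form $4G_4^3+27G_6^2$ lies in the prime ideal $\ker\rho$, which contains no linear form. So this form is zero, and
$$G_4=-3h^2,\qquad G_6=2h^3,\qquad\rho(s)=\rho(h)$$
for a non-zero $w$-homogeneous quadratic form $h(x,y)$.

If $w_x=w_y$, then $f=F$ and $S$ is singular along a curve, which is impossible. So $w_x>w_y$ and $h=cx^{2-j}y^j$. In the chart $x=1$, the terms of lowest order in $y$ of $g_4$ and $g_6$ are $-3c^2y^{2j}$ and $2c^3y^{3j}$. If $j\ge1$, then $g$ has multiplicity $3$ at $s=y=0$, and its cubic part is $(s-cy)^2(s+2cy)$ or $s^3$. The corresponding singularity of $S$ is neither of type $\mathrm A$ nor of type $\mathrm D_4$, contradicting $(B)$. Thus $h=cx^2$ and $w_s=2w_x$.

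$b)$ In the chart $x=1$, the derivative $\partial_sg$ has a simple root $s=\gamma(y)\in\k[[y]]$ with $\gamma(0)=c$. Let $n\ge1$ be the order of $g(\gamma(y),y)$. The point $(y,s,t)=(0,c,0)$ of $S$ is smooth if $n=1$, and of type $\mathrm A_{n-1}$ otherwise. So $n\le4$ by $(B)$.

Let $\gamma_2(x,y)$ be the quadratic form with $\gamma_2(1,y)\equiv\gamma(y)\bmod y^3$, and put $s'=s-\gamma_2$. Then
$$f=t^2+s'^3+b_2s'^2+b_4s'+b_6,$$
where the $b_i$ are binary forms with $y\nmid b_2$, $y^3\mid b_4$ and $\ord_y(b_6)=n$. Since $\rho(s)=\rho(h)$, we have $\delta(s')<2w_x$.

$c)$ Put $\mu=w_x-w_y$ and $\sigma=\min(2w_x-\delta(s'),\,n\mu/2)$, so that $0<\sigma\le2\mu$. In the coordinates $x,y,s',t$, keep $w_x,w_y$ and take the new weights
$$w_{s'}=2w_x-\sigma\ge\delta(s'),\qquad w_t=3w_x-\sigma.$$
The degrees of $s'^3$, $b_2s'^2$, $b_4s'$ and $b_6$ fall short of $6w_x$ by $3\sigma$, $2\sigma$, at least $3\mu+\sigma$, and $n\mu$ respectively. Hence $d=6w_x-2\sigma=2w_t$ and $w_t\ge\delta(t)$. The new leading form is
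$$F=t^2+c_1x^2s'^2+c_2x^{6-n}y^n,\qquad c_1\ne0.$$
Let $\rho$ now refer to these weights. If $c_2\ne0$, then $\rho(\partial_yF)\ne0$. If $c_2=0$, then $\sigma<n\mu/2$, so $w_{s'}=\delta(s')$ and $\rho(\partial_{s'}F)\ne0$. In both cases Proposition~\ref{Prop:Weights} gives $d=6$. But $d\ge(6-n)w_x+nw_y>6$, because $w_x>w_y\ge1$ and $n\le4$.
\end{proof}

\begin{lemma}\label{Lem:Lift}
Every automorphism $\varphi$ of $U=\p\setminus S$ lifts to $\tilde U=\operatorname{Spec}\Lambda$.
\end{lemma}
\begin{proof}
The variety $\tilde U$ is smooth, and $U=\tilde U/\mu_e$, where $\mu_e$ acts with weights $a$, freely outside a finite set. The residue $\omega$ of $dx_0\wedge\dots\wedge dx_3/(f-1)$ vanishes nowhere on $\tilde U$. An element $\zeta\in\mu_e$ multiplies it by $\zeta^{\sum a_i}=\zeta$. So $\omega^{\otimes e}$ descends to a pluricanonical form on $U$ without zeros or poles. The units on $U$ are constant, so $\varphi^*\omega^{\otimes e}=c^e\omega^{\otimes e}$ with $c\in\k^*$.

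Write $\omega=h\omega_0$, where $\omega_0$ is a rational form on $U$. Then $\k(\tilde U)=\k(U)(h)$ has degree $e$ over $\k(U)$, and $h^e\in\k(U)$. In terms of the Jacobian $J=\varphi^*\omega_0/\omega_0$, we have $\varphi^*(h^e)=(ch/J)^e$. So $h\mapsto ch/J$ extends $\varphi^*$ to an automorphism of $\k(\tilde U)$. It preserves the integral closure $\Lambda$ of $\k[U]$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Aut}$]
Suppose that $S$ has no $(-K_S)$-polar cylinder. Let $\varphi\in\Aut(U)$, and let $\tilde\varphi$ be a lift. Proposition~\ref{Prop:Unique} gives $\delta_0\circ\tilde\varphi^*=\delta_0$. On $\k[U]$ we have $\delta_0=-e\ord_S$. So $\varphi^*$ preserves each space $H^0(\p,mS)$, and $\varphi$ extends to $\p=\Proj\bigoplus_mH^0(\p,mS)$.

Conversely, if $S$ has such a cylinder, then $U$ contains an open subset $Z\times\A^1$ by \cite[Theorem~C]{CDP}. Shrinking $Z$, we may assume that this subset is affine and different from $U$. As the class group of $U$ is finite, the subset is defined by $h\ne0$ for a non-constant $h\in\k[U]$. Being a unit on the cylinder, $h$ is constant along $\A^1$. Multiplying the derivative along $\A^1$ by a power of $h$ gives a non-zero locally nilpotent derivation $\partial$ of $\k[U]$ with $\partial h=0$.

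Choose $u$ with $\partial u\ne0$ and $\partial^2u=0$. The automorphism $\exp(h^m\partial)$ sends $u$ to $u+h^m\partial u$. For large $m$ it does not preserve $\ord_S$, so it does not extend to $\p$.
\end{proof}

\section{Hypersurfaces and quotients}\label{Sec:Examples}
\begin{corollary}
Let $S\subset\p^n$ be a smooth hypersurface of degree $d\le n$, with $n\ge3$. Then $\p^n\setminus S$ is super-rigid if and only if $d=n$ and $\alpha(S)=1$. The complement of the Fermat hypersurface of degree $n$ is not super-rigid.
\end{corollary}
\begin{proof}
A hyperplane section shows that $\alpha(S)\le1/(n+1-d)$, so the first claim follows from Theorem~\ref{Thm:Criterion}. The Fermat hypersurface of degree $n$ has a hyperplane section which is a cone, of multiplicity $n$ at its vertex. Hence $\alpha(S)\le(n-1)/n$.
\end{proof}

A general hypersurface of degree $n\ge6$ has $\alpha(S)=1$ \cite{Puk}, so both behaviours occur in the same smooth family.

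\begin{corollary}
Let $G\subset\mathrm{GL}(n,\k)$ be a finite group without reflections, with $n\ge2$. Then $\A^n/G$ is super-rigid if and only if its singularity at the origin is weakly exceptional, that is, has a unique plt blow-up.
\end{corollary}
\begin{proof}
The variety $\p^n/G$ is a Fano completion \cite[\S3]{CDP}. Its pair $(S,\Delta_S)$ is $\p^{n-1}/G$ with the orbifold branch divisor. This is also the pair induced on the exceptional divisor of the quotient of the blow-up of the origin. By \cite{Kud}, the singularity is weakly exceptional if and only if the $\alpha$-invariant of this pair is at least $1$. Now apply Theorem~\ref{Thm:Criterion}.
\end{proof}

\begin{example}
A smooth cubic surface $S$ has $\alpha(S)\le3/4$ \cite{Che}. So neither $\p^3\setminus S$ nor the complement of a smooth hyperplane section in a smooth cubic threefold is super-rigid.

For $V=\{w^2x+x^3+y^3+z^3=1\}\subset\A^4$, a second completion can be written down. Give $(w,x,y,z,u)$ the weights $(4,1,3,3,1)$, and put
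$$X'=\{w^2x+y^3+z^3+x^3u^6=u^9\},\qquad S'=X'\cap\{u=0\}.$$
The affine cone over $S'$ is also the usual cone over a cubic surface with one point of type $\mathrm D_4$, so it is klt. By inversion of adjunction, $(X',S')$ is plt. The class group of $V$ is trivial, so $X'$ is $\Q$-factorial of Picard rank $1$. This completion has index $2$, whereas the closure of $V$ in $\p^4$ has index $1$.
\end{example}

\begin{thebibliography}{BCHM}
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BHJ]{BHJ} S.~Boucksom, T.~Hisamoto, M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem[Che]{Che} I.~Cheltsov, \emph{Log canonical thresholds of del Pezzo surfaces}, Geom. Funct. Anal. 18 (2008).
\bibitem[CDP]{CDP} I.~Cheltsov, A.~Dubouloz, J.~Park, \emph{Super-rigid affine Fano varieties}, Compos. Math. 154 (2018); arXiv:1712.09148.
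\bibitem[CPW1]{CPW1} I.~Cheltsov, J.~Park, J.~Won, \emph{Affine cones over smooth cubic surfaces}, J. Eur. Math. Soc. 18 (2016).
\bibitem[CPW2]{CPW2} I.~Cheltsov, J.~Park, J.~Won, \emph{Cylinders in singular del Pezzo surfaces}, Compos. Math. 152 (2016).
\bibitem[KPZ]{KPZ} T.~Kishimoto, Yu.~Prokhorov, M.~Zaidenberg, \emph{$\mathbb G_a$-actions on affine cones}, Transform. Groups 18 (2013).
\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.
\bibitem[Kud]{Kud} S.~Kudryavtsev, \emph{Pure log terminal blow-ups}, Math. Notes 69 (2001).
\bibitem[Li]{Li} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).
\bibitem[ML]{ML} L.~Makar-Limanov, \emph{On the hypersurface $x+x^2y+z^2+t^3=0$ in $\mathbb C^4$ or a $\mathbb C^3$-like threefold which is not $\mathbb C^3$}, Israel J. Math. 96 (1996).
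\bibitem[Par]{Park} J.~Park, \emph{$\mathbb G_a$-actions on the complements of hypersurfaces}, Transform. Groups 27 (2022).
\bibitem[Pro]{Pro} Yu.~Prokhorov, \emph{Blow-ups of canonical singularities}, in: Algebra (Moscow, 1998), de Gruyter, 2000.
\bibitem[Puk]{Puk} A.~Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. 69 (2005).
\bibitem[SU]{SU} I.~Shestakov, U.~Umirbaev, \emph{Poisson brackets and two-generated subalgebras of rings of polynomials}, J. Amer. Math. Soc. 17 (2004).
\bibitem[Xu]{Xu} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).
\end{thebibliography}
\end{document}
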